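\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\own}{\mathrm{own}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bt}{\boldsymbol{t}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bC}{\boldsymbol{C}}
\newcommand{\boldf}{\boldsymbol{f}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Dyes}{\mathcal{D}^+}
\newcommand{\Dno}{\mathcal{D}^-}

\title{Approximating the Distance to Monotonicity:\\ An $n^{1/3}$ Barrier for Adaptive Algorithms and a Tight Threshold}
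\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the distance of a function $f\colon\cube\to\{0,1\}$ to monotonicity can be approximated with polynomially many queries, given that the distance is at least $\alpha$. Pallavoor, Raskhodnikova, and Waingarten achieved the ratio $\widetilde O(\sqrt n)$, proved a lower bound for nonadaptive algorithms, and left the adaptive case open. We prove that, for every constant $\kappa\in(0,1/3]$, the ratio $n^{1/3-\kappa}$ requires $2^{\Omega(n^\kappa)}$ queries, even for adaptive and quantum algorithms and even when $\alpha=n^{-1/2}$. Thus no polynomial-query algorithm achieves a constant, polylogarithmic, or $n^{o(1)}$ ratio, a possibility left open by a question of Seshadhri (Property Testing Review, 2014). We also give a nonadaptive polynomial-time algorithm with ratio $\widetilde O((\sqrt n/\alpha)^{1/3})$. The two bounds match for every $\alpha\ge n^{-1/2}$: the best ratio is $\widetilde\Theta(\min\{1/\alpha,(\sqrt n/\alpha)^{1/3}\})$ for nonadaptive, adaptive, and quantum algorithms alike.
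\end{abstract}

\section{Introduction}

A property tester~\cite{RS96,GGR98} decides from few queries whether a large object has a property or is far from having it. Parnas, Ron, and Rubinfeld~\cite{PRR06} introduced two versions of this task that allow for noise in the input: tolerant testing and distance approximation. This paper concerns both tasks for monotonicity of Boolean functions.

Write $x\preceq y$ if $x_i\le y_i$ for all $i\in[n]$. A function $f$ on $\cube$ is \emph{monotone} if $x\preceq y$ implies $f(x)\le f(y)$. For Boolean functions, $\dist(f,g)$ is the fraction of points where $f\ne g$, and $\eps_f$ is the minimum of $\dist(f,g)$ over monotone $g$. Note that $\eps_f\le1/2$. An edge $\{x,y\}$ of the hypercube with $x\prec y$ is \emph{decreasing} if $f(x)>f(y)$.

\begin{definition}[Approximation algorithm, tolerant tester]
A \emph{$K$-approximation algorithm with promise $\alpha$} gets oracle access to a function $f\colon\cube\to\{0,1\}$ with $\eps_f\ge\alpha$. With probability at least $2/3$, its output $\hat\eps$ satisfies $\eps_f\le\hat\eps\le K\eps_f$. An \emph{$(\alpha,\eps)$-tolerant tester} accepts $f$ if $\eps_f\le\alpha$ and rejects $f$ if $\eps_f\ge\eps$, in each case with probability at least $2/3$. An algorithm is \emph{nonadaptive} if its queries do not depend on the answers it receives.
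\end{definition}

Fattal and Ron~\cite{FR10} obtained the ratio $O(n)$ with $\poly(n,1/\alpha)$ queries, and Seshadhri~\cite{Ses14} asked how much better one can do. Pallavoor, Raskhodnikova, and Waingarten~\cite{PRW22} reached $\widetilde O(\sqrt n)$. They also showed that a nonadaptive algorithm needs $2^{n^\kappa}$ queries for the ratio $n^{1/2-\kappa}$, on functions whose distances lie between about $1/n$ and $1/\sqrt n$. They asked whether adaptivity helps. To our knowledge, the published results do not exclude even a constant ratio with polynomially many adaptive queries.

\subsection{Our Contributions}

Throughout, $\widetilde O$ and $\widetilde\Theta$ hide factors polylogarithmic in $n/\alpha$.

\subsubsection{Approximating the Distance to Monotonicity}

Our algorithm beats the ratio $\sqrt n$ by a polynomial factor whenever $\alpha$ is polynomially larger than $1/n$.

\begin{theorem}[Approximation Algorithm]\label{thm:alg}
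There is a nonadaptive algorithm that, given $\alpha\in(0,1/2)$ and oracle access to any $f\colon\cube\to\{0,1\}$, runs in time $\poly(n,1/\alpha)$ and outputs $\hat\eps$ such that, with probability at least $2/3$,
\[
\eps_f\le\hat\eps\le O\big(\log^2(n/\alpha)\big)\cdot n^{1/6}\max\{\eps_f,\alpha\}^{2/3}.
\]
In particular, it is an $\widetilde O((\sqrt n/\alpha)^{1/3})$-approximation algorithm with promise $\alpha$.
\end{theorem}

The algorithm averages $f$ over random noise, rounds the average at a random threshold, and estimates one side of a directed isoperimetric inequality for the rounded function. The resulting quantity is always an upper bound on $\eps_f$. We show that it is not too large when the noise rate is chosen well.

\subsubsection{Lower Bounds for Adaptive and Quantum Algorithms}

Our main result is a lower bound that holds without any restriction on adaptivity.

\begin{theorem}[Approximation Lower Bound]\label{thm:approx-lb}
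There is a constant $c>0$ such that the following holds for all sufficiently large $n$. Let $\alpha\in(0,1/2)$, let $R=\min\{n,\sqrt n/\alpha\}^{1/3}$, and let $1\le K\le\min\{R,c/\alpha\}$. Then every $K$-approximation algorithm with promise $\alpha$, randomized or quantum, makes at least $\frac cn\cdot2^{cR/K}$ queries.
\end{theorem}

For $\alpha=n^{-1/2}$, the ratio $n^{1/3-\kappa}$ therefore requires $2^{\Omega(n^\kappa)}$ queries. We derive Theorem~\ref{thm:approx-lb} from a bound for tolerant testers.

\begin{theorem}[Tolerant Testing Lower Bound]\label{thm:tol-lb}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$. If $n^{-1/6}\le\eps\le c$ and $0<\alpha<\eps$, then every $(\alpha,\eps)$-tolerant tester, randomized or quantum, makes at least $\frac cn\cdot2^{c\,\alpha n^{1/4}/\eps^{3/2}}$ queries.
\end{theorem}

\subsubsection{The Threshold}

Combining the bounds locates the boundary between polynomial and superpolynomial query complexity.

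\begin{corollary}\label{cor:threshold}
The following statements hold for nonadaptive, adaptive, and quantum algorithms alike.
\begin{enumerate}
\item For $n^{-1/2}\le\alpha<1/2$, the best approximation ratio achievable with promise $\alpha$ and $\poly(n)$ queries is $\widetilde\Theta(\min\{1/\alpha,(\sqrt n/\alpha)^{1/3}\})$.
\item For $n^{-1/6}\le\eps\le c$, the largest $\alpha$ for which there is an $(\alpha,\eps)$-tolerant tester with $\poly(n)$ queries is $\widetilde\Theta(\eps^{3/2}/n^{1/4})$.
\end{enumerate}
\end{corollary}

\begin{proof}
The algorithms come from Theorem~\ref{thm:alg}, except that the ratio $1/\alpha$ is achieved by always answering $1/2$. For the lower bounds, apply Theorem~\ref{thm:approx-lb} with $K=\min\{R/\log^2n,c/\alpha\}$ (there is nothing to prove if $K<1$), and Theorem~\ref{thm:tol-lb} with $\alpha=\eps^{3/2}n^{-1/4}\log^2n$.
\end{proof}

For example, when $\eps$ is a small constant, efficient testers tolerate a $\widetilde\Theta(n^{-1/4})$ fraction of errors. The algorithm of~\cite{PRW22} tolerates about $n^{-1/2}$.

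Corollary~\ref{cor:threshold} answers the question about adaptivity for all $\alpha\ge n^{-1/2}$: it improves the ratio by at most a polylogarithmic factor. We do not settle the question for smaller $\alpha$. For $\alpha=n^{-O(1)}$ below $n^{-1/2}$, the best adaptive ratio lies between $n^{1/3}$ and $\min\{\sqrt n,(\sqrt n/\alpha)^{1/3}\}$, up to polylogarithmic factors.

\subsection{Comparison to Earlier Approaches}

The nonadaptive lower bounds of~\cite{PRW22} and of Chen, De, Li, Nadimpalli, and Servedio~\cite{CDLNS24} hide a set of \emph{action variables} along which monotonicity is violated. An adaptive algorithm can search for such a set by flipping one coordinate at a time. We hide something else. Our hard functions consist of many small violating regions, called cells, and an algorithm may learn every cell it meets. What it cannot learn is whether different cells can be repaired by changing the \emph{same} points. In one distribution they can, and in the other they cannot.

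Several ingredients come from earlier work. The cells are carried by the dual of Talagrand's random DNF~\cite{Tal96}. Belovs and Blais~\cite{BB16} attached a separate function to each term of this DNF. Chen et al.~\cite{CDLNS24} widened the terms to $\sqrt n/\eps$ variables, restricted them to a thin band of layers, and used $\sqrt n/\eps$ action variables; we use the same sizes. The new ingredient is a way to group cells into clusters that share their repairs. To show that the clusters are undetectable, we interpolate between the two distributions and apply the polynomial method~\cite{BBCMW01}, in the style of the lower bounds for collisions~\cite{AS04} and small-range distributions~\cite{Zha12}.

On the algorithmic side, it was noted in~\cite{PRW22} that the isoperimetric quantity of Khot, Minzer, and Safra~\cite{KMS18} is a poor estimator of $\eps_f$, because a few scattered errors can inflate it. We apply it after smoothing $f$. The rule that charges an edge to its endpoint of larger degree, and the idea of trading off a matching against an edge count, are from~\cite{PRW22}.

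\subsection{Previous Work}

Monotonicity testing began with~\cite{GGLRS00}. For constant $\eps$, standard testing takes $\widetilde O(\sqrt n)$ nonadaptive queries~\cite{KMS18} and $\widetilde O(n^{1/4})$ quantum queries~\cite{BB15}. Adaptive lower bounds rose from $\widetilde\Omega(n^{1/4})$~\cite{BB16} to $\widetilde\Omega(n^{1/3})$~\cite{CWX17} and then to $n^{1/2-\kappa}$ for every constant $\kappa>0$~\cite{CCCPS25}. These are also the best published adaptive lower bounds that we know of for distance approximation.

For nonadaptive tolerant testers, Chen et al.~\cite{CDLNS24} proved a bound of $2^{\Omega(n^{1/4}/\sqrt\eps)}$ when both distance parameters and their difference are $\Theta(\eps)$, for $\eps\ge1/\sqrt n$. A related construction gives a nonadaptive bound for distribution-robust testing~\cite{CFHS26}. With $2^{\widetilde O(\sqrt n)}$ queries, $\eps_f$ can be estimated to any constant additive error; see~\cite{LRV22,LV23}. Tal and Yuan~\cite{TY26} showed that quantum queries give an advantage in tolerant junta testing. For monotonicity, Corollary~\ref{cor:threshold} shows that they do not move the threshold.

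\section{An Approximation Algorithm for the Distance to Monotonicity}

In this section, we prove Theorem~\ref{thm:alg}. Random variables are set in boldface. The point $\bx$ is uniform in $\cube$, and the threshold $\bt$ is uniform in $[0,1)$. We write $x^{(i)}$ for $x$ with its $i$th bit flipped, and $\|\varphi\|_1$ for $\E|\varphi(\bx)|$. We use the following inequality, proved in~\cite[Theorem~1.9]{KMS18} up to a logarithmic factor and sharpened in~\cite{PRW22}.

\begin{theorem}[\cite{KMS18,PRW22}]\label{thm:kms}
There is a constant $C_0$ with the following property. Let $F\colon\cube\to\{0,1\}$. Assign each decreasing edge of $F$ arbitrarily to one of its endpoints, and let $a(x)$ be the number of edges assigned to $x$. Then $\eps_F\le C_0\E\sqrt{a(\bx)}$.
\end{theorem}

\begin{definition}[Degree, ownership]
For a Boolean function $F$, let $\deg_F(x)$ be the number of decreasing edges incident on $x$. A decreasing edge is \emph{owned} by its endpoint of larger degree, with ties going to the lower endpoint. Let $\own_F(x)$ be the number of edges owned by $x$.
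\end{definition}

\begin{definition}[Smoothing, the estimator]
For $k\ge2$, let $\mu_k$ be the distribution on $\cube$ in which the bits are independent and equal $1$ with probability $1/k$. Let $T_k\varphi(x)=\E_{\bz\sim\mu_k}[\varphi(x\oplus\bz)]$. For $h\colon\cube\to[0,1]$ and $t\in[0,1)$, let $h_t$ be the indicator of $\{x:h(x)>t\}$. Define
\begin{equation}\label{eq:gamma}
\Gamma_f(h)=\E_{\bx,\bt}\Big[\,|f(\bx)-h_{\bt}(\bx)|+C_0\sqrt{\own_{h_{\bt}}(\bx)}\,\Big].
\end{equation}
\end{definition}

The algorithm estimates $\Gamma_f(h)$ for empirical versions $h$ of $T_kf$.

\begin{algorithm}[\texttt{SmoothMono}$(\alpha,f)$]\label{alg:main}
Let $m=\lceil C_1n^3\log(n/\alpha)/\alpha^2\rceil$ for a large constant $C_1$.
\begin{enumerate}
\item For each power of two $k$ with $2\le k\le2n/\alpha$:
\begin{enumerate}
\item Draw $\bz_1,\dots,\bz_m\sim\mu_k$ independently, and define $h^{k}(x)=\frac1m\sum_{j=1}^mf(x\oplus\bz_j)$.
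\item Draw $m$ independent pairs $(\bx,\bt)$. Let $\hat\Gamma_k$ be the average over these pairs of the bracket in~\eqref{eq:gamma}, with $h=h^{k}$.
\end{enumerate}
\item Return $\min\{1/2,\ \alpha+\min_k\hat\Gamma_k\}$.
\end{enumerate}
\end{algorithm}

Theorem~\ref{thm:alg} follows from the next two lemmas.

\begin{lemma}\label{lem:sound}
For every Boolean $f$ and every $h\colon\cube\to[0,1]$, we have $\eps_f\le\Gamma_f(h)$.
\end{lemma}

\begin{proof}
For each $t$, we have $\eps_f\le\dist(f,h_t)+\eps_{h_t}$. Apply Theorem~\ref{thm:kms} to $h_t$ and average over $t$.
\end{proof}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $2\le k\le2n/\alpha$, and let $h\colon\cube\to[0,1]$ satisfy $|h(x)-T_kf(x)|\le\alpha/n$ for all $x$. Then
\[
\Gamma_f(h)=O\Big(\frac{\sqrt n}k+\sqrt k\,\log^2(n/\alpha)\max\{\eps_f,\alpha\}\Big).
\]
\end{lemma}

We prove Lemma~\ref{lem:key} in Section~\ref{sec:key}.

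\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The bracket in~\eqref{eq:gamma} depends only on $f(x)$ and on the values of $h$ within Hamming distance $2$ of $x$. Each value of $h^k$ costs $m$ queries, at locations that do not depend on $f$. So Algorithm~\ref{alg:main} is nonadaptive and runs in time $\poly(n,1/\alpha)$.

By Hoeffding's inequality and a union bound over $k$ and over all $2^n$ points, with probability at least $5/6$ every $h^k$ is within $\alpha/n$ of $T_kf$ everywhere. The bracket lies in $[0,1+C_0\sqrt n]$, so with probability at least $5/6$ we have $|\hat\Gamma_k-\Gamma_f(h^k)|\le\alpha$ for every $k$. Assume that both events occur.

By Lemma~\ref{lem:sound}, the output is at least $\eps_f$. For the upper bound, let $\bar\eps=\max\{\eps_f,\alpha\}$, and let $k$ be the least power of two with $k\ge(\sqrt n/\bar\eps)^{2/3}$. Then $2\le k\le2n/\alpha$. By Lemma~\ref{lem:key}, the output is at most $\Gamma_f(h^k)+2\alpha=O(\log^2(n/\alpha)\,n^{1/6}\bar\eps^{\,2/3})$.
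\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}

Let $g$ be a monotone Boolean function with $\dist(f,g)=\eps_f$. Set
\[
\xi=f-g,\qquad u=T_k|\xi|,\qquad\eta=\alpha/n,\qquad L=\ln(k/\eta).
\]
Then $\E u(\bx)=\eps_f$ and $1\le L=O(\log(n/\alpha))$. The function $T_kg$ is monotone, because the noise can be generated by resampling each bit with probability $2/k$. Also,
\begin{equation}\label{eq:close}
\|h-T_kg\|_1\le\eta+\|T_k\xi\|_1\le\eta+\eps_f.
\end{equation}

We start with the first term of $\Gamma_f(h)$, whose expectation is $\|f-h\|_1$. A monotone Boolean function has total influence $\sum_i\Pr[g(\bx)\ne g(\bx^{(i)})]\le\sqrt n$; see~\cite{OD14}. Applying the noise one coordinate at a time gives $\|g-T_kg\|_1=\Pr[g(\bx)\ne g(\bx\oplus\bz)]\le\sqrt n/k$. Hence
\begin{equation}\label{eq:first}
\|f-h\|_1\le\sqrt n/k+2\eps_f+\eta.
\end{equation}

For the second term, let $\phi(d)=\min\{d,\sqrt{kd}\}$. For integers $0\le a\le d$, with the convention $0/0=0$,
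\begin{equation}\label{eq:split}
\sqrt a\le\sqrt k\cdot\frac ad+\frac{\phi(d)}{\sqrt k}.
\end{equation}
Indeed, if $d\le k$, this follows from the AM--GM inequality. If $d>k$, then $\sqrt a\le\sqrt d=\phi(d)/\sqrt k$. We apply~\eqref{eq:split} with $a=\own_{h_t}(x)$ and $d=\deg_{h_t}(x)$ and bound the two summands separately. The first is the size of a fractional matching.

\begin{claim}\label{clm:matching}
$\E_{\bx,\bt}\big[\own_{h_{\bt}}(\bx)/\deg_{h_{\bt}}(\bx)\big]\le\eps_f+\eta$.
\end{claim}

\begin{proof}
Fix a Boolean function $F$, and give each decreasing edge $\{x,y\}$ weight $1/\max\{\deg_F(x),\deg_F(y)\}$. The total weight is $\sum_x\own_F(x)/\deg_F(x)$, and the weight incident on any one vertex is at most $1$. The points where $F$ differs from a nearest monotone function meet every decreasing edge. So the total weight is at most $\eps_F2^n$.

Now take $F=h_t$. Since $(T_kg)_t$ is monotone, $\E[\eps_{h_{\bt}}]\le\E[\dist(h_{\bt},(T_kg)_{\bt})]=\|h-T_kg\|_1$. The claim follows from~\eqref{eq:close}.
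\end{proof}

For the second summand, define the \emph{drop} of an edge $\{v,v'\}$ with $v\prec v'$ to be $\max\{0,h(v)-h(v')\}$. Let $\Delta_1(x)\ge\dots\ge\Delta_n(x)$ be the drops of the edges at $x$. The next claim, a variant of the level-1 inequality (see~\cite{OD14}), says that smoothing prevents many of them from being large.

\begin{claim}\label{clm:drops}
For all $x\in\cube$ and $j\in[n]$, we have $\Delta_j(x)\le2L\,u(x)\max\{k/j,\sqrt{k/j}\}+4\eta$.
\end{claim}

\begin{proof}
Let $S$ be the set of dimensions of the $j$ largest drops at $x$. Since $T_kf=T_kg+T_k\xi$ and $T_kg$ is monotone,
\begin{equation}\label{eq:drop-sum}
j\Delta_j(x)\le\sum_{i\in S}|T_k\xi(x^{(i)})-T_k\xi(x)|+2j\eta.
\end{equation}
Let $\delta=1/k$. The ratio $\mu_k(z^{(i)})/\mu_k(z)$ equals $(1-\delta)/\delta$ if $z_i=1$ and $\delta/(1-\delta)$ if $z_i=0$. Therefore,
\[
T_k\xi(x^{(i)})-T_k\xi(x)=\frac{1-2\delta}{\delta(1-\delta)}\E_{\bz\sim\mu_k}\big[\xi(x\oplus\bz)(\bz_i-\delta)\big].
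\]
The leading factor lies in $[0,k]$. Let $\tau_i\in\{-1,1\}$ be the sign of the left-hand side, and let $\bY=\sum_{i\in S}\tau_i(\bz_i-\delta)$. Then the sum in~\eqref{eq:drop-sum} is at most $k\,\E[|\xi(x\oplus\bz)|\cdot|\bY|]$.

The variable $\bY$ is a sum of independent mean-zero terms bounded by $1$, and its variance is at most $j/k$. Let $y=2L\max\{1,\sqrt{j/k}\}$. By Bernstein's inequality, $\Pr[|\bY|>y]\le2e^{-L}=2\eta/k$. Since $|\xi|\le1$ and $|\bY|\le j$,
\[
k\,\E[|\xi(x\oplus\bz)|\cdot|\bY|]\le ky\,u(x)+2j\eta.
\]
Substitute this into~\eqref{eq:drop-sum} and divide by $j$.
\end{proof}

\begin{claim}\label{clm:degree}
$\E_{\bx,\bt}\big[\phi(\deg_{h_{\bt}}(\bx))\big]\le4kL(1+\ln n)\,\eps_f+8\alpha$.
\end{claim}

\begin{proof}
Fix $x$. If an edge $\{v,v'\}$ at $x$, with $v\prec v'$, is decreasing for $h_t$, then both $t$ and $h(x)$ lie in $[h(v'),h(v)]$. So its drop is at least $|t-h(x)|$. It follows that $\Pr[\deg_{h_{\bt}}(x)\ge j]\le2\Delta_j(x)$.

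The function $\phi$ is concave and $\phi(0)=0$, so $\phi(j)-\phi(j-1)\le\phi(j)/j=\min\{1,\sqrt{k/j}\}$. By Claim~\ref{clm:drops},
\[
\E_{\bt}\big[\phi(\deg_{h_{\bt}}(x))\big]\le2\sum_{j=1}^n\Delta_j(x)\min\{1,\sqrt{k/j}\}\le4L\,u(x)\sum_{j=1}^n\frac kj+8n\eta.
\]
Averaging over $x$ proves the claim.
\end{proof}

By~\eqref{eq:split} and Claims~\ref{clm:matching} and~\ref{clm:degree},
\[
\E_{\bx,\bt}\sqrt{\own_{h_{\bt}}(\bx)}\le\sqrt k(\eps_f+\eta)+4\sqrt k\,L(1+\ln n)\,\eps_f+8\alpha.
\]
Together with~\eqref{eq:first}, this proves Lemma~\ref{lem:key}.

\section{An Adaptive Lower Bound for Tolerant Testers}

In this section, we prove Theorem~\ref{thm:tol-lb}. We construct a distribution $\Dyes$ on functions that are typically close to monotone and a distribution $\Dno$ on functions that are often far from monotone. We then show that no bounded polynomial of low degree tells them apart.

Assume that $n$ is sufficiently large. The construction has two integer parameters: an even number $w$ with $\sqrt n\le w\le n^{2/3}$, and a number $\ell$ with $1\le\ell\le\sqrt w$. Constants in asymptotic notation do not depend on them. We write $|x|$ for the Hamming weight of $x$, and $x_S$ for its restriction to $S\subseteq[n]$.

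\begin{itemize}
\item \textbf{The band.} Let $s_0=\lceil n/2\rceil$ and $W=\lceil n/w\rceil$. Then $\sqrt w\le W\le2n/w\le2\sqrt n$. The \emph{band} is $B=\{x:s_0\le|x|\le s_0+3W\}$, and its lower part is $B_0=\{x:s_0\le|x|\le s_0+W\}$. Each layer in the band holds a $\Theta(1/\sqrt n)$ fraction of the cube. So each of $B$ and $B_0$ holds a $\Theta(\sqrt n/w)$ fraction.

\item \textbf{Frames and cells.} A \emph{frame} is a set $N\subseteq[n]$ of size $2w$. A \emph{cell} is a pair $(N,Z)$, where $N$ is a frame and $Z\subset N$ has size $w$. The cell \emph{covers} $x$ if $x_i=0$ for all $i\in Z$. It \emph{marks} $x$ if it covers $x$ and $|x_N|\ge w/2$.

\item \textbf{The functions $f_C$ and $g_C$.} For a set $C$ of cells, define
\[
f_C(x)=\begin{cases}
0&\text{if }|x|<s_0;\\
0&\text{if }x\in B\text{ and some cell in }C\text{ marks }x;\\
1&\text{otherwise.}
\end{cases}
\]
Define $g_C$ in the same way, with ``covers'' in place of ``marks''. A cell that covers $y$ also covers every $x\preceq y$, so $g_C$ is monotone.

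\item \textbf{The density $\lambda$.} A point of weight $s$ is covered by $M_s=\binom{n-s}w\binom{n-w}w$ cells. Set $\lambda=1/(2M_{s_0})$.
\end{itemize}

\begin{definition}[The distributions $\cD_\sigma$]
For $\sigma\in(0,1]$, generate a random set $\bC$ of cells as follows. Independently for each frame $N$, create a number of \emph{clusters} with frame $N$ that is Poisson with mean $\lambda/\sigma$. Each such cluster contains each cell $(N,Z)$ independently with probability $\sigma$. Let $\bC$ be the union of all clusters. For $\sigma=0$, let $\bC$ contain each cell independently with probability $1-e^{-\lambda}$. In both cases, $\cD_\sigma$ is the distribution of $f_{\bC}$. Finally, set
\[
j_0=\frac w2-\ell,\qquad\sigma^+=\binom{2w-j_0}w^{-1},\qquad\Dyes=\cD_{\sigma^+},\qquad\Dno=\cD_0.
\]
\end{definition}

The points that a cell covers split into an upper half, which is marked, and a lower half, which is not. The lower half keeps the background value $1$, so it is invisible, and it violates monotonicity against the upper half. Under $\Dno$, the lower halves overlap little, and repairs are expensive. Under $\Dyes$, the lower halves of the cells in a cluster pile up inside the small set $\{x:|x_N|<w/2\}$, and one repair serves them all. The upper halves in a cluster remain so sparse that an algorithm is unlikely to find two of them.

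We record two facts. First, let $D$ be a set of cells, $D_N$ of which have frame $N$. For $\sigma>0$, the number of clusters with frame $N$ that meet $D$ is Poisson with mean $\frac\lambda\sigma(1-(1-\sigma)^{D_N})$. Hence
\begin{equation}\label{eq:avoid}
\Pr[\bC\cap D=\emptyset]=\exp\Big(-\lambda\sum_N\sum_{i=0}^{D_N-1}(1-\sigma)^i\Big).
\end{equation}
This formula also holds for $\sigma=0$. In particular, for every $\sigma$, each cell belongs to $\bC$ with probability $1-e^{-\lambda}\le\lambda$.

Second, fix a point $x$ of weight $s$. Let $\Phi_s(j)$ be the number of frames $N$ with $|x_N|=j$, and let $M_s(j)$ be the number of cells that have such a frame and cover $x$. Then
\begin{equation}\label{eq:counts}
\Phi_s(j)=\binom sj\binom{n-s}{2w-j},\qquad
M_s(j)=\Phi_s(j)\binom{2w-j}w=\binom{n-s}w\binom sj\binom{n-s-w}{w-j}.
\end{equation}

\begin{lemma}\label{lem:counts}
If $s_0\le s\le s_0+3W$ and $|j-w/2|\le\sqrt w$, then $\lambda M_s\le1/2$ and $\lambda M_s(j)=\Theta(1/\sqrt w)$.
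\end{lemma}

\begin{proof}
In the band, $M_{s+1}/M_s=1-w/(n-s)$ lies in $[1-3w/n,1]$. Since $W\le2n/w$, we get $\Omega(1)\le\lambda M_s\le1/2$. It remains to show that $H(j)=M_s(j)/M_s$ is $\Theta(1/\sqrt w)$.

By~\eqref{eq:counts}, $H$ is the hypergeometric distribution for $w$ draws from $n-w$ items, of which $s$ are successes. Its variance is at most $w/4$. Its mean exceeds $w/2$ by
\[
\frac{w(2s-n+w)}{2(n-w)}\le\frac{w^2+13n}{2(n-w)}\le\sqrt w,
\]
where we used $w^2\le n\sqrt w$. By Chebyshev's inequality, the interval $I=[w/2-\sqrt w,\,w/2+2\sqrt w]$ has mass at least $3/4$. For $j\in I$,
\[
\frac{H(j+1)}{H(j)}=\frac{w-j}{j+1}\cdot\frac{s-j}{n-s-2w+j+1}=1\pm O\Big(\frac1{\sqrt w}+\frac{w+W}n\Big)=1\pm O\Big(\frac1{\sqrt w}\Big).
\]
So $H$ varies by at most a constant factor on $I$, and therefore $H(j)=\Theta(1/\sqrt w)$ for all $j\in I$.
\end{proof}

\subsection{Distance to Monotonicity}

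We show that the distances under the two distributions differ by a factor of order $\sqrt w/\ell$.

\begin{lemma}\label{lem:far}
There is a constant $c_1\in(0,1)$ such that $\Pr_{\boldf\sim\Dno}[\eps_{\boldf}\ge c_1\sqrt n/w]\ge c_1$.
\end{lemma}

\begin{proof}
For each $j<w/2$, the comparability graph between layers $j$ and $w-j$ of $\{0,1\}^w$ is regular and bipartite, so it has a perfect matching. Fix these matchings. They define an injection $\pi$ on strings of weight less than $w/2$, with $\pi(v)\succeq v$ and $|\pi(v)|=w-|v|$.

Given $C$, call $x\in B_0$ \emph{good} if exactly one cell $(N,Z)\in C$ covers $x$, and this cell satisfies $w/2-\sqrt w\le|x_N|<w/2$. No cell of $C$ marks a good point $x$, so $f_C(x)=1$. Obtain $y$ from $x$ by replacing $x_{N\setminus Z}$ with $\pi(x_{N\setminus Z})$. Then $y\succeq x$ and $|y|\le|x|+2\sqrt w\le s_0+3W$, so $y\in B$. The cell $(N,Z)$ marks $y$, and hence $f_C(y)=0$.

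Every cell that covers $y$ also covers $x$. Thus $(N,Z)$ is the only cell of $C$ that covers $y$, and $y$ determines $x$. The pairs $(x,y)$ are therefore disjoint. A monotone function differs from $f_C$ on at least one point of each pair, so $\eps_{f_C}2^n$ is at least the number of good points.

Under $\Dno$, the cells are independent. A point of weight $s$ in $B_0$ is good with probability
\[
\sum_{w/2-\sqrt w\le j<w/2}M_s(j)\,(1-e^{-\lambda})\,e^{-\lambda(M_s-1)},
\]
which is at least a constant $p>0$ by Lemma~\ref{lem:counts}. The fraction of good points in $B_0$ lies in $[0,1]$ and has mean at least $p$. So it is at least $p/2$ with probability at least $p/2$. Since $|B_0|=\Theta(2^n\sqrt n/w)$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:near}
$\E_{\boldf\sim\Dyes}[\eps_{\boldf}]=O\big(\frac\ell{\sqrt w}\cdot\frac{\sqrt n}w\big)$.
\end{lemma}

\begin{proof}
The function $g_{\bC}$ is monotone and agrees with $f_{\bC}$ outside the band. So it suffices to show that $\Pr[f_{\bC}(x)\ne g_{\bC}(x)]=O(\ell/\sqrt w)$ for each $x\in B$. Let $s=|x|$. The two values differ only if some cell of $\bC$ covers $x$ and has a frame $N$ with $|x_N|<w/2$. In that case, at least one of the following events occurs.
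\begin{enumerate}
\item Some cell of $\bC$ covers $x$ and has a frame $N$ with $j_0<|x_N|<w/2$.
\item Some cluster has a frame $N$ with $|x_N|\le j_0$.
\end{enumerate}
By a union bound over cells and Lemma~\ref{lem:counts}, the first event has probability at most
\[
\sum_{j_0<j<w/2}\lambda M_s(j)=O(\ell/\sqrt w).
\]

For the second event, we take a union bound over frames. For $1\le j\le w/2$, since $s\ge n/2$,
\[
\frac{\Phi_s(j-1)}{\Phi_s(j)}=\frac j{2w-j+1}\cdot\frac{n-s-2w+j}{s-j+1}\le\frac13.
\]
So the second event has probability at most
\[
\frac\lambda{\sigma^+}\sum_{j\le j_0}\Phi_s(j)\le\frac32\cdot\frac{\lambda\,\Phi_s(j_0)}{\sigma^+}=\frac32\,\lambda M_s(j_0)=O(1/\sqrt w).
\]
Here we used the definition of $\sigma^+$, then~\eqref{eq:counts}, and then Lemma~\ref{lem:counts}.
\end{proof}

\subsection{Indistinguishability of the Hard Distributions}

Let $b=\binom{3w/2}w$. Among the cells with a given frame $N$, at most $b$ mark a given point $x$. Indeed, marking requires $|x_N|\ge w/2$, and $Z$ must then be chosen among at most $3w/2$ zeros of $x_N$. Since $\ell\le w/2$,
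\begin{equation}\label{eq:sparse}
\sigma^+b=\prod_{i=1}^\ell\frac{w/2+i}{3w/2+i}\le2^{-\ell}.
\end{equation}
Thus a cluster marks any fixed point with probability at most $2^{-\ell}$. The next lemma turns this into a degree lower bound.

\begin{lemma}\label{lem:indist}
Fix a constant $\gamma\in(0,1)$. Let $p$ be a real polynomial of degree $d$ in the $2^n$ variables $f(x)$, with $p(f)\in[0,1]$ for every Boolean function $f$. If $|\E_{\Dyes}[p]-\E_{\Dno}[p]|\ge\gamma$, then $d=\Omega(2^{\ell/3}/n^{2/3})$.
\end{lemma}

\begin{proof}
Clearly $d\ge1$. For $\sigma\in[0,1]$, let $P(\sigma)=\E_{\cD_\sigma}[p]\in[0,1]$. We show that $P$ extends to a complex disk on which it is not too large, and conclude that it changes slowly near $0$.

The values of $f_{\bC}$ outside the band are fixed. Substitute them into $p$ and make the result multilinear, obtaining $\sum_Xa_X\prod_{x\in X}f(x)$, where $X$ ranges over the subsets of $B$ of size at most $d$. By M\"obius inversion, $a_X$ is a signed sum of $2^{|X|}$ values of $p$, so $|a_X|\le2^d$. There are at most $2^{(n+1)d}$ sets $X$. Hence $\sum_X|a_X|\le2^{(n+2)d}$.

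Let $D(X)$ be the set of cells that mark some point of $X$, and let $D_N(X)$ be the number of them with frame $N$. The monomial $\prod_{x\in X}f_{\bC}(x)$ is the indicator of the event $\bC\cap D(X)=\emptyset$. By~\eqref{eq:avoid},
\[
P(\sigma)=\sum_Xa_X\exp\Big(-\lambda\sum_N\sum_{i=0}^{D_N(X)-1}(1-\sigma)^i\Big).
\]
The right-hand side is an entire function of $\sigma$ with real Taylor coefficients. We have $D_N(X)\le db$, and $\lambda\sum_ND_N(X)\le d/2$ by Lemma~\ref{lem:counts}. Let $\rho=1/(db)$. For complex $\sigma$ with $|\sigma|\le\rho$, each power $(1-\sigma)^i$ above has modulus at most $(1+\rho)^{db}\le e$. Consequently,
\[
|P(\sigma)|\le2^{(n+2)d}\,e^{ed/2}\le2^{(n+4)d}\qquad\text{whenever }|\sigma|\le\rho.
\]

Let $Q$ be the Taylor polynomial of $P$ at $0$ of degree $m=(n+4)d+\lceil\log_2(2/\gamma)\rceil$. By Cauchy's estimates, $|P-Q|\le2^{(n+4)d-m}\le\gamma/2$ on the interval $[0,\rho/2]$. In particular, $|Q|\le2$ there. Markov's inequality for polynomials states that a polynomial $Q$ of degree at most $m$ satisfies $\max|Q'|\le(2m^2/a)\max|Q|$ on $[0,a]$. So $|Q'|\le8m^2/\rho$ on $[0,\rho/2]$. Since $Q(0)=P(0)$, we obtain
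\[
|P(\sigma)-P(0)|\le\gamma/2+8m^2\sigma/\rho\qquad\text{for }0\le\sigma\le\rho/2.
\]
For $\rho/2<\sigma\le1$, this inequality holds trivially, because its right-hand side exceeds $1$.

Taking $\sigma=\sigma^+$ and using~\eqref{eq:sparse} gives $\gamma/2\le8m^2d\,2^{-\ell}$. As $m=O(nd)$, it follows that $n^2d^3=\Omega(2^\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tol-lb}]
Let $c_1$ be the constant from Lemma~\ref{lem:far}. Assume that $n^{-1/6}\le\eps\le c_1/2$, and set
\[
w=2\Big\lfloor\frac{c_1\sqrt n}{2\eps}\Big\rfloor,\qquad\ell=\Big\lfloor\frac{c_2\,\alpha\sqrt w}\eps\Big\rfloor,
\]
where $c_2\in(0,1)$ is a small constant. Then $\sqrt n\le w\le n^{2/3}$ and $\ell\le\sqrt w$. Moreover, $\eps\le c_1\sqrt n/w=O(\eps)$ and $\ell+1=\Omega(\alpha n^{1/4}/\eps^{3/2})$. If $\ell=0$, then for small enough $c$ the claimed bound is less than $1$, and it holds because a tester must make a query. So assume that $\ell\ge1$.

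By Lemma~\ref{lem:far}, a function $\boldf\sim\Dno$ has $\eps_{\boldf}\ge\eps$ with probability at least $c_1$. By Lemma~\ref{lem:near}, a function $\boldf\sim\Dyes$ has $\E[\eps_{\boldf}]=O(c_2\alpha)$. We fix $c_2$ so that this expectation is at most $c_1\alpha/10$. Then $\eps_{\boldf}\le\alpha$ with probability at least $1-c_1/10$.

Consider an $(\alpha,\eps)$-tolerant tester that makes $q$ queries. Repeat it a constant number of times and take the majority, to reduce its error to $c_1/10$. The probability that a randomized or quantum algorithm with $q'$ queries rejects $f$ is a polynomial of degree at most $2q'$ in the values of $f$~\cite{BBCMW01}. So the repeated tester rejects with probability $p(f)\in[0,1]$, where $p$ has degree $O(q)$. We have $\E_{\Dno}[p]\ge0.9c_1$ and $\E_{\Dyes}[p]\le0.2c_1$. Lemma~\ref{lem:indist} with $\gamma=c_1/2$ gives $q=\Omega(2^{\ell/3}/n^{2/3})$, which proves the theorem.
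\end{proof}

\section{From Tolerant Testing to Distance Approximation}

It remains to deduce Theorem~\ref{thm:approx-lb} from Theorem~\ref{thm:tol-lb}. An approximation algorithm may behave arbitrarily on functions that are too close to monotone, so we plant a small violation that guarantees the promise.

\begin{proof}[Proof of Theorem~\ref{thm:approx-lb}]
Let $\mathcal A$ be a $K$-approximation algorithm with promise $\alpha$ for functions of $n$ variables. Set
\[
\eps=\max\{7K\alpha,\,2n^{-1/6}\},\qquad\beta=\frac\eps{7K}\ge\alpha.
\]
Since $K\le n^{1/3}$ and $K\alpha\le c$, we have $1/n\le\beta\le1/4$. Let $r\ge1$ be the integer with $2^{-r-2}<\beta\le2^{-r-1}$, and let $n'=n-r-1\ge n/2$. If $c$ is small enough, then $\eps$ lies in the range that Theorem~\ref{thm:tol-lb} allows in dimension $n'$.

Given $f\colon\{0,1\}^{n'}\to\{0,1\}$, define a function $f'$ of $x\in\{0,1\}^{n'}$, $z\in\{0,1\}^r$, and $v\in\{0,1\}$ by
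\[
f'(x,z,v)=\begin{cases}1-v&\text{if }z=1^r;\\f(x)&\text{otherwise.}\end{cases}
\]
The distance of $f'$ to monotonicity satisfies three inequalities.
\begin{enumerate}
\item The edges along $v$ with $z=1^r$ are disjoint and decreasing. So $\eps_{f'}\ge2^{-r-1}\ge\alpha$, and the promise holds.
\item Each restriction of $f'$ to fixed $v$ and fixed $z\ne1^r$ equals $f$. So $\eps_{f'}\ge(1-2^{-r})\eps_f\ge\eps_f/2$.
\item If $g$ is a monotone function nearest to $f$, then $g(x)\vee[z=1^r]$ is monotone. So $\eps_{f'}\le\eps_f+2^{-r-1}\le\eps_f+2\beta$.
\end{enumerate}
Run $\mathcal A$ on $f'$, simulating each query with $O(1)$ queries to $f$. With probability at least $2/3$, its output is at most $3K\beta$ when $\eps_f\le\beta$, and at least $\eps/2=3.5K\beta$ when $\eps_f\ge\eps$. This gives a $(\beta,\eps)$-tolerant tester for functions of $n'$ variables. The exponent in Theorem~\ref{thm:tol-lb} for this tester is a constant multiple of
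\[
\frac{\beta\,(n')^{1/4}}{\eps^{3/2}}=\frac{(n')^{1/4}}{7K\sqrt\eps}=\Omega\Bigg(\min\Bigg\{\frac{n^{1/3}}K,\ \bigg(\frac{(\sqrt n/\alpha)^{1/3}}K\bigg)^{3/2}\Bigg\}\Bigg).
\]
Since $K\le R$, this is $\Omega(R/K)$, as required.
\end{proof}

\end{document}
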